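\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathcal A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\k}{\Bbbk}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Modular resonance and torsion of Milnor fibers]{Uniform bounds for modular resonance and for torsion in Milnor fibers of arrangements}
\author{Claude}
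\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first Aomoto--Betti numbers of complex hyperplane arrangements of rank at least three are bounded by an absolute constant, in every characteristic. The same holds for the number of generators of the torsion in the first homology of the Milnor fiber. We also show that a rank $r$ local system on the complement, over any field, has first cohomology of dimension less than $8r$ if no meridian has eigenvalue $1$. The proofs use harmonic maps to Euclidean buildings.
\end{abstract}

\maketitle

\section{Introduction and statement of results}
\label{sect:intro}

Let $\A$ be a central arrangement of $n$ hyperplanes in $\C^l$, with complement $M$, reduced defining polynomial $f$, and Milnor fiber $F=f^{-1}(1)$. The coinvariants of the monodromy $h_*$ on $H_1(F,\Z)$ are free of rank $n-1$, so that
\[
H_1(F,\Z)\cong \Z^{n-1}\oplus T(\A),\qquad T(\A):=(h_*-1)H_1(F,\Z).
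\]
The group $T(\A)$ carries all the torsion and all the nontrivial eigenvalues. For an arrangement of rank $2$, it is free of rank $(n-1)(n-2)$. In higher rank there is no known formula for it.

The main combinatorial tool for studying $T(\A)$ is the Orlik--Solomon algebra $A^*_{\k}(\A)\cong H^*(M,\k)$ over a field $\k$, generated by classes $a_H$, $H\in\A$; see \cite{OS}. Multiplication by an element $\omega=\sum\omega_Ha_H$ turns it into a cochain complex, the {\em Aomoto complex}. For $\omega_1=\sum a_H$ and a prime $p$, one obtains the {\em Aomoto--Betti number}
\[
\beta_p(\A):=\dim H^1(A^*_{\F_p}(\A),\omega_1).
\]
It bounds the multiplicity of each eigenvalue of order $p^s$, $s\ge1$ \cite{PS1}.

These invariants have turned out to be small whenever they could be computed in rank at least $3$. M\u acinic and Papadima \cite{MP} proved that graphic arrangements have $\beta_3\le1$, and $\beta_p=0$ for $p\ne3$. Papadima and Suciu \cite{PS2} proved that $\beta_3\le2$ if no rank $2$ flat has multiplicity $6,9,12,\dots$. Yoshinaga \cite{Yo} found an arrangement for which $T(\A)$ has $2$--torsion. Our main results say that the invariants are bounded, with no assumption on the number of hyperplanes or on the multiplicities.

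\begin{thm}
\label{thm:aomoto}
There is an absolute constant $C$ with the following property. If $\A$ is a complex arrangement of rank at least $3$, $\k$ is any field, and all coefficients of $\omega\in A^1_{\k}(\A)$ are nonzero, then
\[
\dim_{\k}H^1(A^*_{\k}(\A),\omega)\le C.
\]
In particular, $\beta_p(\A)\le C$ for every prime $p$.
\end{thm}

For local systems the bound is explicit, and holds in every rank. Call a local system on $M$ {\em fixed-point free} if no meridian of a hyperplane has eigenvalue $1$.

\begin{thm}
\label{thm:local}
Let $\A$ be a complex arrangement of rank at least $3$, and let $V$ be a fixed-point free local system of rank $r\ge1$ on $M$, over any field. Then
\[
\dim H^1(M,V)<8r.
\]
\end{thm}

Since the characteristic is arbitrary, we can pass to integral homology.

\begin{thm}
\label{thm:milnor}
There is an absolute constant $C'$ such that $T(\A)$ is generated by at most $C'$ elements, for every complex arrangement $\A$ of rank at least $3$. In particular, the torsion subgroup of $H_1(F,\Z)$ is a sum of at most $C'$ cyclic groups.
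\end{thm}

Complex realizability is essential. The matroids built in \cite{PS2} from the affine spaces over $\F_3$ have unbounded $\beta_3$. For topological line arrangements, Sugawara \cite{Su} showed that $b_1(F)$ can be unbounded within a single combinatorial type.

The closest earlier work is that of Xie, Yu and Zheng \cite{XYZ}. They combined the Hodge index theorem with a Hirzebruch inequality to prove that the eigenvalues on $H^1(F,\C)$ have order at most $5$. We follow their plan of opposing two inequalities for the multiplicities. However, their first inequality comes from holomorphic $1$--forms, which do not detect modular classes.

We use instead the Bogomolov--Gieseker inequality for filtered local systems. Over $\C$, this was proposed by Simpson \cite{Si2} and proved by Mochizuki \cite{Mo}; related inequalities for complex vector configurations appear in \cite{DSW, dBP}. We need it for coefficients in a finite field, where no holomorphic bundle is available, and we prove that version in Section \ref{sect:harmonic} from the regularity theory of Gromov and Schoen \cite{GS}. Section \ref{sect:marked} applies it to line arrangements, and Section \ref{sect:supports} supplies the additional estimates needed for Aomoto complexes.

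Our results do not decide whether $H_1(F)$ is combinatorially determined, and they do not bound the order of its torsion. The constants are probably far from optimal; see Remark \ref{rk:sharp}.

\section{Homology of Milnor fibers and local groups}
\label{sect:local}

\subsection{}
\label{ss21}
The group $\pi_1(F)$ is the kernel of the homomorphism $\pi_1(M)\to\Z$ which sends all meridians to $1$. A generic $3$--dimensional linear section preserves $\pi_1(M)$, with its meridians, and the Orlik--Solomon algebra in degrees $\le2$; see \cite[Section 2]{MP}. So from now on $\A$ is a set of $n$ lines in $\PP^2$, {\em not all concurrent}, with projective complement $U$. The surjection $\pi_1(M)\to\pi_1(U)$ has central cyclic kernel, with generator $\delta$.

The letter $x$ denotes an intersection point of $\A$, and $m_x\ge2$ is the number of lines through $x$. Counting pairs of lines gives
\begin{equation}
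\label{eq:pairs}
\sum_x m_x(m_x-1)=n(n-1).
\end{equation}
The fundamental group $\pi_x$ of the complement of $\A$ in a small ball around $x$ is generated by meridians $\mu_1,\dots,\mu_{m_x}$, whose product $\delta_x$ is central. A local section of $M\to U$ maps $\pi_x$ to $\pi_1(M)$. We will often use that a $1$--cocycle $z$ of a group satisfies
\begin{equation}
\label{eq:comm}
(g-1)z(g')=(g'-1)z(g)\quad\text{whenever } gg'=g'g.
\end{equation}

\begin{lemma}
\label{lem:descend}
Let $V$ be an irreducible fixed-point free local system of rank $r$ on $M$.
\begin{enumerate}
\item Either $H^1(M,V)=0$, or $V$ and all its $1$--cocycles descend to $\pi_1(U)$.
\item For each $x$, $\dim H^1(\pi_x,V)\le(m_x-2)r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Schur's lemma, $\delta-1$ is invertible or zero. In the first case, \eqref{eq:comm} shows that each cocycle is a coboundary. In the second, it gives $(\mu-1)z(\delta)=0$ for a meridian $\mu$, hence $z(\delta)=0$.

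(2) A cocycle vanishing on $\mu_1,\dots,\mu_{m_x-1}$ vanishes on $\delta_x$, by \eqref{eq:comm}, and is therefore zero. The coboundaries form a space of dimension $r$.
\end{proof}

\subsection{}
\label{ss23}
For $\eta=\sum\eta_La_L\in A^1_{\k}(\A)$, put $\Sigma_x\eta=\sum_{L\ni x}\eta_L$. It is well known (see \cite[Lemma 3.3]{LY}) that $\omega\eta=0$ if and only if
\begin{equation}
\label{eq:aomoto}
(\Sigma_x\omega)\,\eta_L=(\Sigma_x\eta)\,\omega_L\quad\text{for all $x$ and all } L\ni x.
\end{equation}
We write $Z(\omega)$ for the space of such $\eta$. Thus $H^1(A^*_{\k}(\A),\omega)=Z(\omega)/\k\omega$.

Let $\Lambda=\k[t^{\pm1}]$, and let every meridian act on $\Lambda$--modules by $t$. Set $\k_\lambda=\Lambda/(t-\lambda)$. Fix a meridian $\mu_0$. Conjugation by $\mu_0$ makes $H_1(F,\k)$ a $\Lambda$--module killed by $t^n-1$. Since $\pi_1(M)=\pi_1(F)\rtimes\langle\mu_0\rangle$, we have
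\begin{equation}
\label{eq:hom}
\Hom_\Lambda(H_1(F,\k),Q)=\{z\in Z^1(\pi_1(M),Q)\mid z(\mu_0)=0\}
\end{equation}
for every $\Lambda$--module $Q$.

\begin{lemma}
\label{lem:blocks}
Let $z$ be a cocycle of $\pi_1(M)$ with values in $\Lambda/(t-\lambda)^j$, and let $\bar z$ be its reduction to $\k_\lambda$.
\begin{enumerate}
\item If $\bar z$ is not constant on the meridians $\mu_1,\dots,\mu_{m_x}$ at $x$, then $(t-\lambda)^j$ divides $t^{m_x}-1$.
\item If $\lambda=1$ and $j\ge2$, then $\bar z\in H^1(M,\k)$ belongs to $Z(\omega_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:comm}, $(t^{m_x}-1)z(\mu_i)=(t-1)z(\delta_x)$ for all $i$. So $t^{m_x}-1$ kills the differences $z(\mu_i)-z(\mu_{i'})$. In case (1), one of these is a unit. In case (2), the same identity read modulo $(t-1)^2$ gives $m_x\bar z(\mu_i)=\bar z(\delta_x)$, which is \eqref{eq:aomoto}.
\end{proof}

\section{Harmonic maps and intersection numbers}
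\label{sect:harmonic}

\subsection{The building of a vector space}
\label{ss31}
Let $W$ be a vector space of dimension $N$ over a finite field. Let $\B=\B(W)$ be the set of formal sums $\sum b_j[S_j]$, where $b_j\ge0$ and the $S_j$ form a flag of proper nonzero subspaces. We set $[0]=[W]=0$. Points of $\B$ are {\em compatible} if the subspaces occurring in them form a flag; compatible points can be added. Define
\[
\ip{[S],[S']}=\dim(S\cap S')-\frac{\dim S\,\dim S'}{N},
\]
extend bilinearly in the coefficients, and put $|\xi|^2=\ip{\xi,\xi}$ and $d(\xi,\zeta)^2=|\xi|^2-2\ip{\xi,\zeta}+|\zeta|^2$.

Then $\B$ is the Euclidean cone over the Tits building of $W$. It is a proper CAT(0) space and a Euclidean building \cite{KL}. The sums of coordinate subspaces for a given basis form an {\em apartment}. We identify it with the hyperplane $\sum y_i=0$ in $\R^N$, sending each coordinate subspace to the projection of its indicator vector. Any two points lie in an apartment. Subdivision along the walls $y_i-y_j\in\Z$ makes $\B$ a locally finite simplicial building.

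On an apartment, the coefficient of $[S]$ is either zero or of the form $(\min_{i\in I}y_i-\max_{i\notin I}y_i)_+$. So it is a Lipschitz function on $\B$. For a flag $\sigma$, let $\B_\sigma$ be the open convex set where all members of $\sigma$ have positive coefficient. In apartments adapted to $\sigma$, split a vector into its block averages and its block components of sum zero. This gives an isometry onto an open subset,
\begin{equation}
\label{eq:split}
\B_\sigma\hookrightarrow\E_\sigma\times\B'_\sigma .
\end{equation}
Here $\E_\sigma$ is the Euclidean space spanned by the $[S]$, $S\in\sigma$, and $\B'_\sigma$ is the product of the buildings of the graded pieces of $\sigma$.

\subsection{}
\label{ss32}
A map from a Riemannian domain to $\B$ is {\em harmonic} if it locally minimizes energy. We use the following facts.

\smallskip
(H1) \cite{GS, KS} The Dirichlet problem with Lipschitz data has a unique solution. The squared distance between two harmonic maps is subharmonic, and the Riemannian Laplacian of $|u|^2$ is at least $2|\nabla u|^2$. Locally bounded families of harmonic maps are locally uniformly Lipschitz, and their locally uniform limits are harmonic.

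\smallskip
(H2) \cite[Theorem 6.4]{GS} Call a point {\em regular} for a harmonic map $u$ if a neighborhood is mapped into an apartment. The remaining, singular, points form a closed set of Hausdorff codimension at least $2$. On any compact subdomain there are Lipschitz functions $0\le\psi_j\le1$, vanishing near the singular set and tending to $1$ off it, with $\int|\nabla\nabla u|\,|\nabla\psi_j|\to0$.

\smallskip
We normalize $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. If the domain is a K\"ahler surface, we define on the regular set
\[
\Psi(u)=\ip{d^cu\wedge dd^cu},\qquad \Phi(u)=\ip{dd^cu\wedge dd^cu}.
\]
These forms do not depend on the choice of apartment.

\begin{lemma}
\label{lem:harm}
Let $\Omega$ be a coordinate ball in a K\"ahler surface.
\begin{enumerate}
\item If $u\colon\Omega\to\B$ is harmonic, then $\Psi(u)$ and $\Phi(u)$ are locally integrable, $\Phi(u)\le0$, and $d\Psi(u)=\Phi(u)$ as currents.
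\item If $D\subset\Omega$ is a complex curve, a bounded harmonic map $u\colon\Omega\setminus D\to\B$ extends harmonically to $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is the Siu--Sampson argument, as in \cite[Section 7]{GS}. By harmonicity $dd^cu$ is primitive, so $\Phi=-|dd^cu|^2\,d\mathrm{vol}$. Since $u$ is locally Lipschitz, $|\Psi|=O(|dd^cu|)$ locally. For a test function $\chi$, Stokes' formula for $\chi^2\psi_j\Psi$ and (H2) give
\[
\int\chi^2\psi_j|dd^cu|^2\le \mathrm{const}\cdot\int|\chi|\,|\nabla\chi|\,\psi_j|dd^cu|+o(1).
\]
By Cauchy--Schwarz and Fatou's lemma, $dd^cu$ is locally square integrable. Now apply Stokes' formula to $\chi\psi_j\Psi$ and let $j\to\infty$.

(2) The curve $D$ has capacity zero. Testing the inequality for $|u|^2$ in (H1) against cutoffs of bounded energy shows that $u$ has finite energy on any smaller ball. Let $v$ solve the Dirichlet problem there, with the boundary values of $u$. Then $d(u,v)^2$ is bounded and subharmonic off $D$, hence subharmonic across $D$. Its boundary values vanish, so $u=v$.
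\end{proof}

Here is the form of the Bogomolov--Gieseker inequality that we need. Deducing a uniform estimate from stability is the method of Uhlenbeck--Yau and Simpson \cite{Si1}. Harmonic maps of logarithmic growth into buildings, with the growth dictated by monodromy, are constructed in \cite{DM, BDDM}.

\begin{prop}
\label{prop:index}
Let $(Y,\kappa)$ be a compact connected K\"ahler surface, and $D=\bigcup D_i$ a nonempty simple normal crossing divisor. Let a finite group $G$ act on $(Y,\kappa,D)$, and linearly on $W$. Let $\xi_i\in\B(W)$ be assigned equivariantly to the components $D_i$, with $\xi_i$ and $\xi_j$ compatible whenever $D_i$ meets $D_j$. Assume that
\begin{equation}
\label{eq:stable}
\sum_i(D_i\cdot\kappa)\,\ip{\xi_i,\zeta}<0\quad\text{for every $G$--fixed }\zeta\in\B\setminus\{0\}.
\end{equation}
Then $\sum_{i,j}\ip{\xi_i,\xi_j}\,D_i\cdot D_j\le0$.
\end{prop}

\begin{proof}
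Normalize the Laplacian by $dd^cg\wedge\kappa=(\Delta g)\kappa^2$. Choose, equivariantly, smooth functions $\tau_i\ge0$ on $Y\setminus D_i$ such that $\tau_i+\log|z_i|^2$ is smooth for each local equation $z_i$ of $D_i$. We arrange that $\tau_i$ vanishes to infinite order at its zeros, and that supports have a common point only if the corresponding curves do. As currents,
\[
dd^c\tau_i=\theta_i-[D_i],
\]
where $\theta_i$ is a smooth form in the class of $D_i$. So $q_i=\Delta\tau_i$ extends smoothly to $Y$, and $\int q_i\kappa^2=D_i\cdot\kappa$. By compatibility,
\[
u_0=\sum_i\tau_i\xi_i\colon Y\setminus D\longrightarrow\B
\]
is well defined, and is locally a smooth map to an apartment.

\smallskip
{\em Step 1: a differential inequality.} Let $u$ be harmonic on an open subset of $Y\setminus D$. Put
\[
\rho=d(u,u_0),\qquad g_i=\ip{u,\xi_i}-\ip{u_0,\xi_i},
\]
so that $|g_i|\le|\xi_i|\rho$. We claim that, weakly,
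\begin{equation}
\label{eq:diff}
\tfrac12\Delta\rho^2\ge-\sum_iq_ig_i .
\end{equation}
Near a regular point $y$, the pair $(u,u_0)$ maps smoothly to a product of two apartments, on which $\frac12d^2$ is convex. Take a subgradient $(e,e_0)$ at $(u(y),u_0(y))$. If $q_i(y)\ne0$, then $\tau_i(y)>0$. We may then differentiate $\frac12d^2$ in the second variable in both directions $\pm\xi_i$, and we find $e_0\cdot\xi_i=-g_i(y)$. Thus $\frac12\rho^2$ has a smooth lower support function at $y$ whose Laplacian there is $e\cdot\Delta u+e_0\cdot\Delta u_0=-\sum q_ig_i$. This proves \eqref{eq:diff} on the regular set. It holds across the singular set as well, because that closed set has $3$--dimensional Hausdorff measure zero and $\rho^2$ is locally Lipschitz.

\smallskip
{\em Step 2: a harmonic map at bounded distance from $u_0$.} Exhaust $Y\setminus D$ by smoothly bounded, relatively compact, $G$--invariant domains $\Omega_k$, $k\ge1$. Let $u_k$ be harmonic on $\Omega_k$ with boundary values $u_0$. It is equivariant, by uniqueness. Extend the corresponding functions $\rho_k$ and $g_{i,k}$ by zero. Since $\rho_k^2$ is nonnegative with zero boundary values, \eqref{eq:diff} then holds on all of $Y$. Set $R_k=\sup\rho_k$. Integration and the Green representation formula give
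\begin{equation}
\label{eq:two}
\sum_i\int_Yq_ig_{i,k}\,\kappa^2\ge0,\qquad
R_k^2\le\frac{\int_Y\rho_k^2\,\kappa^2}{\int_Y\kappa^2}+O(R_k).
\end{equation}

Suppose that $R_k\to\infty$ along a subsequence. By (H1), we may assume that $u_k/R_k$ converges locally uniformly to a harmonic map $v$ on $Y\setminus D$, with $|v|\le1$. The squared distance from $v$ to any point is bounded and subharmonic. So it extends subharmonically to $Y$, and is constant. Hence $v$ is a constant $\zeta$, fixed by $G$. Divide the inequalities \eqref{eq:two} by $R_k$ and $R_k^2$ respectively. By dominated convergence, $\sum(D_i\cdot\kappa)\ip{\zeta,\xi_i}\ge0$ and $|\zeta|\ge1$. This contradicts \eqref{eq:stable}.

Therefore $R_k$ is bounded, and a subsequence of $(u_k)$ converges to a harmonic map $u\colon Y\setminus D\to\B$ with $d(u,u_0)$ bounded.

\smallskip
{\em Step 3: behavior along $D$.} Let $y\in D$ and $I=\{i\mid y\in D_i\}$. Let $\sigma$ be the flag of subspaces occurring in the $\xi_i$, $i\in I$. Their coefficients in $u_0$ tend to infinity at $y$, and hence so do their coefficients in $u$. On a small ball around $y$, minus $D$, the map $u$ thus takes values in $\B_\sigma$. Use \eqref{eq:split} to write
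\[
u=(v,u'),\qquad v=\sum_{i\in I}\tau_i\xi_i+b .
\]
Both $v$ and $u'$ are harmonic, while $b$ and $u'$ are bounded. By Lemma \ref{lem:harm}(2), $u'$ extends harmonically across $D$. Since $\Delta b=-\sum_{i\in I}q_i\xi_i$, the function $b$ extends smoothly. It follows that $dd^cv$ extends to a smooth closed form $\alpha$, and that $g_i$ is smooth near $y$ for $i\in I$. Thus $g_i$ is smooth in a whole neighborhood of $D_i$, and
\begin{equation}
\label{eq:res}
\ip{\xi_i,\alpha}=dd^cg_i+\sum_j\ip{\xi_i,\xi_j}\theta_j\qquad(i\in I),
\end{equation}
because both sides equal $dd^c\ip{u,\xi_i}$ off $D$.

\smallskip
{\em Step 4: integration.} Near $y$ we have $\Psi(u)=\ip{d^cv\wedge\alpha}+\Psi(u')$ almost everywhere. By Lemma \ref{lem:harm}(1) and \eqref{eq:res}, the forms $\Psi(u)$ and $\Phi(u)$ are integrable on $Y$, and
\[
d\Psi(u)=\Phi(u)-\sum_i[D_i]\wedge\Big(dd^cg_i+\sum_j\ip{\xi_i,\xi_j}\theta_j\Big)
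\]
as currents on $Y$. Evaluating on the constant function $1$ gives
\[
\sum_{i,j}\ip{\xi_i,\xi_j}\,D_i\cdot D_j=\int_Y\Phi(u)\le0.\qedhere
\]
\end{proof}

\section{Marked local systems on line arrangement complements}
\label{sect:marked}

\subsection{}
\label{ss41}
Let $X$ be the blow-up of $\PP^2$ at all intersection points of $\A$, including the double points. Then $X\setminus U$ has simple normal crossings. Its components are the strict transforms $\tilde L$ and the exceptional curves $E_x$. By a {\em punctured neighborhood} of a component, we mean the intersection of $U$ with a small tubular neighborhood.

\begin{definition}
\label{def:marking}
Let $W$ be a local system of rank $N$ on $U$. A {\em marking of rank $w\ge1$} consists of local subsystems $W_L$ of rank $w$, on a punctured neighborhood of each $\tilde L$, and $W_x$ of some rank $w_x$, on a punctured neighborhood of each $E_x$, such that $W_L\subset W_x$ near $\tilde L\cap E_x$. It is {\em stable} if
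\[
\sum_{L\in\A}\rk(W_L\cap W')<\frac{nw}{N}\rk W'
\]
for every proper nonzero local subsystem $W'\subset W$ on $U$.
\end{definition}

\begin{prop}
\label{prop:marked}
A stable marking of a local system over a finite field satisfies
\[
n^2\Big(1-\frac wN\Big)\le\sum_xm_x^2\Big(1-\frac w{w_x}\Big).
\]
\end{prop}

\begin{proof}
Write $W$ also for a stalk, and let $e=|GL(W)|$. Let $G$ be the image of $\pi_1(U)$ in $GL(W)\times H_1(U,\Z/e)$, and let $Y\to X$ be the corresponding normal $G$--cover. Since some line misses $x$, the meridians of $\tilde L$ and $E_x$ are part of a basis of $H_1(U,\Z)$. So at each crossing the cover has the form $(z_1,z_2)\mapsto(z_1^e,z_2^e)$, as in Hirzebruch's construction \cite{Hi}. Hence $Y$ is smooth and projective, and the preimage $D$ of $X\setminus U$ has simple normal crossings.

The pullback of $W$ is constant, and the marking attaches a subspace to each component of $D$, equivariantly. To the components over $\tilde L$ and over $E_x$ we assign, respectively,
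\[
\xi_L=[W_L],\qquad\xi_x=\frac{m_xw}{w_x}[W_x].
\]
These are compatible where the components meet.

A $G$--fixed point of $\B(W)$ is a nonnegative combination of points $[W']$, with $W'$ a local subsystem. So \eqref{eq:stable} amounts to finitely many strict inequalities. If $\kappa$ is replaced by the pullback of the Fubini--Study form, they are the inequalities of Definition \ref{def:marking}. They persist after adding a small multiple of an invariant K\"ahler form. Thus Proposition \ref{prop:index} applies.

The intersection sum on $Y$ is $|G|/e^2$ times the corresponding sum on $X$. On $X$ we have $E_x^2=-1$ and, by \eqref{eq:pairs}, $\sum\tilde L^2=n-\sum m_x=n^2-\sum m_x^2$. Moreover $|\xi_L|^2=w(1-w/N)$ and, for components that meet,
\[
|\xi_x|^2=m_x\ip{\xi_L,\xi_x}=m_x^2w^2\Big(\frac1{w_x}-\frac1N\Big).
\]
Therefore
\[
w\Big(1-\frac wN\Big)\Big(n^2-\sum_xm_x^2\Big)+\sum_xm_x^2w^2\Big(\frac1{w_x}-\frac1N\Big)\le0.
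\]
Dividing by $w$ gives the assertion.
\end{proof}

Cohomology classes give rise to stable markings. For $h=r=1$, the next inequality is the modular counterpart of the criterion of \cite{XYZ}.

\begin{prop}
\label{prop:classes}
Let $V$ be an irreducible fixed-point free local system of rank $r$ on $U$, over a finite field. Let $H\subset H^1(U,V)$ be a subspace of dimension $h$, and let $h_x$ be the dimension of its image in $H^1(\pi_x,V)$. Then
\[
\frac h{h+r}\,n^2\le\sum_x\frac{h_x}{h_x+r}\,m_x^2 .
\]
\end{prop}

\begin{proof}
Let $Z$ be the space of cocycles of $\pi_1(U)$ with class in $H$. The coboundary map embeds $V$ in $Z$, so $\dim Z=h+r$. The conjugation action on cocycles is given by
\[
g\cdot z=z+z(g),\qquad\text{where } z(g)\in V\subset Z.
\]
In particular, $g$ fixes $z$ exactly when $z(g)=0$. For a meridian $\mu$, we have $Z=V\oplus Z^\mu$, because $\mu-1$ is invertible on $V$.

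Let $W=Z^*$. Let $W_L$ be the annihilator of $Z^{\mu}$, where $\mu$ is the meridian of $L$. As $\mu$ is central in the fundamental group of the punctured neighborhood of $\tilde L$, this is a local subsystem there, of rank $r$. Let $W_x$ be the annihilator of $Z^{\pi_x}$. Since $Z^{\pi_x}$ consists of the cocycles vanishing on $\pi_x$, the rank of $W_x$ is $h_x+r$. We have obtained a marking.

A nonzero submodule of $Z$ contains a nonzero element $g\cdot z-z$ of $V$, and so contains $V$. Dually, every proper subsystem $W'\subset W$ annihilates $V$. From $Z=V\oplus Z^\mu$ we get $W'\cap W_L=0$. Hence the marking is stable, and Proposition \ref{prop:marked} applies.
\end{proof}

\subsection{}
\label{ss45}
The opposing inequality is due to Langer \cite[Proposition 11.3.1]{La}: if $m_x\le2n/3$ for all $x$, then
\begin{equation}
\label{eq:langer}
\sum_xm_x^2\ge\tfrac43n^2 .
\end{equation}

\begin{lemma}
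\label{lem:num}
Let $\nu$ and $\nu_x$ be real numbers with $1\le\nu_x\le\min(\nu,m_x-1)$ and
\[
n^2\Big(1-\frac1\nu\Big)\le\sum_xm_x^2\Big(1-\frac1{\nu_x}\Big).
\]
Then $\nu<9$. If $\nu=2$, there is a point $x$ with $\nu_x>1$ and $m_x\le5$.
\end{lemma}

\begin{proof}
Suppose first that $m_P>2n/3$ for some point $P$, and let $s=n-m_P\ge1$. At any other point $x$, at least $m_x-1$ of the lines miss $P$. Using $\nu_P\le\nu$, we get
\[
(n^2-m_P^2)\Big(1-\frac1\nu\Big)\le\sum_{x\ne P}m_x^2\,\frac{m_x-2}{m_x-1}\le\frac94\sum_{x\ne P}(m_x-1)(m_x-2)\le\frac94s^2 .
\]
Since $n^2-m_P^2>5s^2$, it follows that $\nu<2$.

Otherwise \eqref{eq:langer} holds. We use the identity
\[
m^2\,\frac{m-2}{m-1}=\frac{16}9m(m-1)-\frac23m^2-\frac{m(m-4)^2}{9(m-1)}.
\]
Summing over $x$, and applying \eqref{eq:pairs} and \eqref{eq:langer}, gives $1-1/\nu<16/9-8/9$. So $\nu<9$.

Finally, let $\nu=2$, so that $n^2\le\sum_{\nu_x>1}m_x^2$. If all these points had $m_x\ge6$, then
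\[
n^2\le\tfrac32\sum_xm_x(m_x-2)=\tfrac32\Big(2n(n-1)-\sum_xm_x^2\Big)<n^2,
\]
which is absurd.
\end{proof}

\section{Supports of Aomoto cocycles}
\label{sect:supports}

\subsection{}
\label{ss51}
The marking defined by Aomoto cocycles need not be stable, and we will have to pass to a subarrangement. To control its size, we use the complex Szemer\'edi--Trotter theorem \cite{To, Za}: for $n$ lines in $\PP^2$ and $j\ge2$, there are $O(n^2/j^3+n/j)$ points of multiplicity at least $j$. Summing over dyadic ranges gives an absolute constant $c\ge1$ such that any set of $n$ complex lines satisfies
\begin{equation}
\label{eq:st}
\sum_{a\le m_x\le b}m_x^2\le c\Big(\frac{n^2}a+nb\Big)\qquad(a\ge2,\ b>0).
\end{equation}
Put $\gamma=1/(33c)$. In this section, $\omega\in A^1_{\k}(\A)$ has no zero coefficient, and $\supp\eta=\{L\mid\eta_L\ne0\}$.

\begin{lemma}
\label{lem:support}
If $0\ne\eta\in Z(\omega)$, then the lines of $\supp\eta$ are not all concurrent, and $|\supp\eta|\ge\gamma n$.
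\end{lemma}

\begin{proof}
Let $S=\supp\eta$ and $S'=\A\setminus S$, of sizes $s$ and $s'$. Let $s_x$ and $s'_x$ count their lines through $x$. By \eqref{eq:aomoto}, $s_x$ is never equal to $1$. If all lines of $S$ passed through a point $P$, any line of $\A$ missing $P$ would produce a point with $s_x=1$. This proves the first claim.

Given $x$, choose $L\in S$ missing $x$. The lines of $S'$ through $x$ meet $L$ in distinct points, each of which lies on another line of $S$. Hence $s'_x\le s$. Also $\sum s_x\le s^2$ and $\sum s_x^2\le2s^2$, since $s_x\ne1$ and $\sum s_x(s_x-1)=s(s-1)$.

Let $a=16c$, and split the sum $ss'=\sum s_xs'_x$ according to whether $s'_x<a$. Cauchy--Schwarz and \eqref{eq:st}, applied to $S'$, give
\[
ss'\le as^2+\sqrt2\,s\,\sqrt{c\,(s'^2/a+s's)}.
\]
If $s'\ge as$, the last term is at most $ss'/2$, and so $s'\le2as$. In all cases $n\le(1+2a)s\le33cs$.
\end{proof}

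Given $\eta\in Z(\omega)$, call $\eta_L/\omega_L$ the {\em color} of the line $L$.

\begin{lemma}
\label{lem:small}
There is an absolute constant $K$ such that, for every $\eta\in Z(\omega)\setminus\k\omega$, two lines of different colors meet at a point of multiplicity at most $K$.
\end{lemma}

\begin{proof}
Choose $a\ge2$ with $2/a+12c/(\gamma a)<\gamma/2$, and let $K=a^5$. Suppose the assertion fails for $\eta$. Then $n>a^5$. By Lemma \ref{lem:support}, applied to the cocycles $\eta-\lambda\omega$, each line differs in color from at least $\gamma n$ lines.

Call $x$ {\em large} if $m_x>n/a$, and {\em medium} if $a\le m_x\le n/a$. Lines of different colors meet only at such points. Call a line {\em good} if it contains at most one large point and meets at most $\gamma n/6$ other lines at medium points. By \eqref{eq:pairs} there are at most $2a^2$ large points, so at most $2a^4<2n/a$ lines contain two of them. By \eqref{eq:st}, at most $12cn/(\gamma a)$ lines violate the second condition. So fewer than $\gamma n/2$ lines fail to be good.

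Take a good line $L$. It contains a large point $P$, through which pass all but at most $\gamma n/6$ of the lines of other colors. One of these lines through $P$ is good, and the same statement applies to it, with the same point $P$. So the number $s$ of lines missing $P$ is at most $\gamma n/3$. In particular $m_P\ge2s$.

The lines missing $P$ cannot all have the same color $\lambda$, since $\supp(\eta-\lambda\omega)$ would then be concurrent. Choose two of them, of different colors. Each line through $P$ differs in color from one of the two. By \eqref{eq:aomoto}, their intersection is not a double point, so it lies on a second line missing $P$. Each of the two chosen lines contains at most $s-1$ such points. Thus $m_P\le2(s-1)$, a contradiction.
\end{proof}

\section{Proof of Theorems A, B and C}
\label{sect:proofs}

\subsection{}
\label{ss61}
It suffices to prove Theorems \ref{thm:aomoto} and \ref{thm:local} over finite fields. Indeed, the data are defined over a finitely generated subring $R\subset\k$ in which the coefficients $\omega_L$, respectively the determinants $\det(\mu-1)$ of the meridians, are units. The residue fields of $R$ at maximal ideals are finite. Under reduction, the dimension of the space of $1$--cocycles cannot drop, while that of the coboundaries stays equal to $1$, respectively $r$.

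\subsection{}
\label{pfa}
{\bf Proof of Theorem \ref{thm:aomoto}.}
For a subspace $Z\subset Z(\omega)$, let $\supp Z$ be the union of the supports of its elements. Among the nonzero subspaces minimizing $|\supp Z|/\dim Z$, choose one of least dimension. Put $S=\supp Z$ and $N=\dim Z$. By Lemma \ref{lem:support}, $S$ is not concurrent and $|S|\ge\gamma n$.

We apply Section \ref{sect:marked} to the arrangement $S$ and the constant local system $W=Z^*$. For $L\in S$, let $W_L$ be spanned by the nonzero functional $\eta\mapsto\eta_L$. At a point $x$ lying on $s_x\ge2$ lines of $S$, let $W_x$ be the sum of the corresponding $W_L$. By \eqref{eq:aomoto}, the $s_x$ functionals are proportional if $\Sigma_x\omega\ne0$, and have sum zero otherwise. So $w_x\le s_x-1$.

Let $W'$ be a proper nonzero subspace of $W$, with annihilator $Z'\subset Z$. By the choice of $Z$,
\[
\#\{L\in S\mid W_L\subset W'\}=|S|-|\supp Z'|<|S|-\frac{|S|}{N}\dim Z'=\frac{|S|}N\dim W' .
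\]
So the marking is stable. Proposition \ref{prop:marked} and Lemma \ref{lem:num}, with $\nu=N$ and $\nu_x=w_x$, give $N\le8$. Finally $|S|/N\le n/\dim Z(\omega)$, whence
\[
\dim Z(\omega)\le\frac{Nn}{|S|}\le\frac8\gamma .
\]
We may take $C=8/\gamma$. \qed

\subsection{}
\label{pfb}
{\bf Proof of Theorem \ref{thm:local}.}
The composition factors of $V$ are fixed-point free, and $\dim H^1$ is subadditive in exact sequences. So we may assume that $V$ is irreducible, with $h=\dim H^1(M,V)>0$. By Lemma \ref{lem:descend}, $V$ descends to $U$, with the same first cohomology, and $h_x\le(m_x-2)r$. By Proposition \ref{prop:classes}, the numbers
\[
\nu=1+\frac hr,\qquad\nu_x=1+\frac{h_x}r
\]
satisfy the hypotheses of Lemma \ref{lem:num}. Hence $h<8r$. \qed

\subsection{}
\label{pfc}
{\bf Proof of Theorem \ref{thm:milnor}.}
The least number of generators of $T(\A)$ is $\max_p\dim T(\A)\otimes\F_p$. So it is enough to bound $\dim H_1(F,\k)-(n-1)$, uniformly over the finite fields $\k$ in which $t^n-1$ splits. Write $H_1(F,\k)$ as a sum of cyclic modules $\Lambda/(t-\lambda)^j$. By \eqref{eq:hom}, the projection to a summand is a cocycle $z$, whose reduction $\bar z$ is nonzero and vanishes on $\mu_0$.

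{\em Case $\lambda\ne1$.} For $Q=\k_\lambda$, the right side of \eqref{eq:hom} is isomorphic to $H^1(M,\k_\lambda)$. By Theorem \ref{thm:local}, there are at most $7$ summands for each $\lambda$. Fix one of them. The class of $\bar z$ is nonzero, and descends to $U$ by Lemma \ref{lem:descend}. Apply Proposition \ref{prop:classes} to the line it spans, and then Lemma \ref{lem:num} with $\nu=2$. We find a point $x$, with $m_x\le5$, such that $\bar z$ is not a coboundary on $\pi_x$. Then $\bar z$ is not constant on the meridians at $x$, and $(t-\lambda)^j$ divides $t^{m_x}-1$, by Lemma \ref{lem:blocks}(1). All summands with $\lambda\ne1$ are therefore killed by $\prod_{m=2}^5(t^m-1)/(t-1)$, a polynomial of degree $10$. Their total dimension is at most $70$.

{\em Case $\lambda=1$.} By \eqref{eq:hom}, there are exactly $n-1$ summands. Those with $j\ge2$ give elements $\bar z\in Z(\omega_1)$, by Lemma \ref{lem:blocks}(2). These elements are linearly independent and vanish on $\mu_0$, so they are independent modulo $\omega_1$. By Theorem \ref{thm:aomoto}, there are at most $C$ of them. By Lemma \ref{lem:small}, each $\bar z$ is nonconstant on the meridians at some point of multiplicity at most $K$. Lemma \ref{lem:blocks}(1) then gives $j\le K$.

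Altogether, $\dim H_1(F,\k)\le n-1+70+CK$. We may take $C'=70+CK$. \qed

\begin{remark}
\label{rk:sharp}
The linear dependence on $r$ in Theorem \ref{thm:local} cannot be improved. The Hesse pencil maps the complement of its twelve lines to $\PP^1$ minus four points, with connected general fiber and reduced special fibers. Pulling back gives fixed-point free local systems with $\dim H^1\ge2r$, for every $r$.

If all intersection points are double or triple, Proposition \ref{prop:classes} and \eqref{eq:pairs} give $h/(h+r)<3/4$. So the bound in Theorem \ref{thm:local} improves to $\dim H^1<3r$. In rank one this is sharp: the value $2$ is attained by $(z_1^3-z_2^3)(z_2^3-z_3^3)(z_3^3-z_1^3)$, with all meridians acting by the same primitive cube root of unity.
\end{remark}

\begin{thebibliography}{BDDM}

\bibitem[BDDM]{BDDM} D.~Brotbek, G.~Daskalopoulos, Y.~Deng, C.~Mese, {\em Pluriharmonic maps into buildings and symmetric differentials}, arXiv:2206.11835.

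\bibitem[dBP]{dBP} M.~de Borbon, D.~Panov, {\em The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, arXiv:2601.15430.

\bibitem[DM]{DM} G.~Daskalopoulos, C.~Mese, {\em Infinite energy maps and rigidity}, arXiv:2112.13961.

\bibitem[DSW]{DSW} Z.~Dvir, S.~Saraf, A.~Wigderson, {\em Improved rank bounds for design matrices and a new proof of Kelly's theorem}, Forum Math. Sigma {\bf 2} (2014), e4.

\bibitem[GS]{GS} M.~Gromov, R.~Schoen, {\em Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES {\bf 76} (1992), 165--246.

\bibitem[Hi]{Hi} F.~Hirzebruch, {\em Arrangements of lines and algebraic surfaces}, in: Arithmetic and geometry II, Progr. Math. {\bf 36}, Birkh\"auser, 1983, 113--140.

\bibitem[KL]{KL} B.~Kleiner, B.~Leeb, {\em Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES {\bf 86} (1997), 115--197.

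\bibitem[KS]{KS} N.~Korevaar, R.~Schoen, {\em Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. {\bf 1} (1993), 561--659.

\bibitem[La]{La} A.~Langer, {\em Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. {\bf 86} (2003), 358--396.

\bibitem[LY]{LY} A.~Libgober, S.~Yuzvinsky, {\em Cohomology of the Orlik--Solomon algebras and local systems}, Compositio Math. {\bf 121} (2000), 337--361.

\bibitem[MP]{MP} A.~D.~M\u acinic, \c S.~Papadima, {\em On the monodromy action on Milnor fibers of graphic arrangements}, Topology Appl. {\bf 156} (2009), 761--774.

\bibitem[Mo]{Mo} T.~Mochizuki, {\em Kobayashi--Hitchin correspondence for tame harmonic bundles II}, Geom. Topol. {\bf 13} (2009), 359--455.

\bibitem[OS]{OS} P.~Orlik, L.~Solomon, {\em Combinatorics and topology of complements of hyperplanes}, Invent. Math. {\bf 56} (1980), 167--189.

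\bibitem[PS1]{PS1} \c S.~Papadima, A.~I.~Suciu, {\em The spectral sequence of an equivariant chain complex and homology with local coefficients}, Trans. Amer. Math. Soc. {\bf 362} (2010), 2685--2721.

\bibitem[PS2]{PS2} \c S.~Papadima, A.~I.~Suciu, {\em The Milnor fibration of a hyperplane arrangement: from modular resonance to algebraic monodromy}, Proc. London Math. Soc. {\bf 114} (2017), 961--1004.

\bibitem[Si1]{Si1} C.~Simpson, {\em Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. {\bf 1} (1988), 867--918.

\bibitem[Si2]{Si2} C.~Simpson, {\em Formalized proof, computation, and the construction problem in algebraic geometry}, arXiv:math/0410224.

\bibitem[Su]{Su} S.~Sugawara, {\em Alexander modules and Milnor fibers of topological line arrangements}, arXiv:2611.32339.

\bibitem[To]{To} C.~D.~T\'oth, {\em The Szemer\'edi--Trotter theorem in the complex plane}, Combinatorica {\bf 35} (2015), 95--126.

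\bibitem[XYZ]{XYZ} B.~Xie, C.~Yu, Z.~Zheng, {\em Monodromy eigenvalues of Milnor fibers for line arrangements}, arXiv:2609.06416.

\bibitem[Yo]{Yo} M.~Yoshinaga, {\em Double coverings of arrangement complements and $2$-torsion in Milnor fiber homology}, Eur. J. Math. {\bf 6} (2020), 1097--1109.

\bibitem[Za]{Za} J.~Zahl, {\em A Szemer\'edi--Trotter type theorem in $\R^4$}, Discrete Comput. Geom. {\bf 54} (2015), 513--572.

\end{thebibliography}

\end{document}
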